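\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\sT}{\mathsf T}
\newcommand{\nn}{\mathfrak n}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hW}{\widehat W}
\newcommand{\hO}{\widehat\Omega}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\mg}{margin}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}
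\title{A Diffusion Limit for AdaBoost in High Dimensions:\\ Exact Learning Curves and a $1/\sqrt2$ Law for the Margin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the high-dimensional limit of the trajectory of AdaBoost, with binary weak learners, exhaustive search and the original step size. The weak learners consist of an arbitrary finite relevant class and $p$ irrelevant random classifiers, where $\log n\ll\log p\ll n$, and the labels are noisy. We prove that the example weights follow a non-linear logistic diffusion, which gives the test error as an explicit function of the number of rounds. When $\log p$ is a power of $n$, the approximation holds uniformly over any polynomial number of rounds, far beyond interpolation. Three consequences follow. AdaBoost does not maximize the margin: it settles at exactly $1/\sqrt2$ of the maximum, whatever the data distribution, and at $\sqrt{1-\beta/2}$ of the maximum under shrinkage $\beta$. Its weights become Gamma distributed. Finally, if the relevant class is rich enough, the test error falls to the Bayes error, rises, and returns to the Bayes error while the classifier interpolates the noise. The main difficulty is that the algorithm may reuse a weak learner on which its weights depend. We control such reuse with a monotonicity argument.
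\end{abstract}

\section{Introduction}

AdaBoost \cite{FS} takes a few lines to state, and its behavior has been debated for almost thirty years. It fits noisy training data exactly, and its test error often keeps improving long afterwards. Most theoretical explanations give upper bounds, or study a modified algorithm whose limit is a convex program. This paper computes what the unmodified algorithm does, round by round, in a high-dimensional model.

\noindent\textbf{Margin-based analyses.} Schapire, Freund, Bartlett and Lee \cite{SFBL} attributed the success of AdaBoost to large margins, and asked for more precise results. Breiman \cite{Br} contested this explanation with an algorithm that attains larger margins and predicts worse. The margin that AdaBoost itself attains is poorly understood. It is at least half of the maximum \cite{SFBL,RW}, and this is essentially tight if the weak learner may return suboptimal classifiers \cite{RSD}. With exhaustive search, small constructed examples show that the maximum can be missed \cite{RDS}. These results leave open what happens on a large random instance.

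\noindent\textbf{Consistency and early stopping.} Boosting is consistent when it is stopped early enough \cite{Ji,ZY,BT}. This theory does not apply once the training error vanishes. Wyner, Olson, Bleich and Mease \cite{WOBM} argued from experiments that later rounds help because they average out the damage done by fitting noise.

\noindent\textbf{Precise asymptotics through the max-$\ell_1$-margin.} Liang and Sur \cite{LS} found the exact limits of the max-$\ell_1$-margin, and of the test error of the corresponding classifier, when $p$ is proportional to $n$. For $p\gg n$, Chinot et al.\ \cite{CKLV} bounded the error of approximate margin maximizers under a vanishing fraction of corrupted labels. Stojanovic, Donhauser and Yang \cite{SDY} proved that the max-$\ell_1$-margin classifier is consistent under constant label noise. All three reach boosting through the fact that it approximates this classifier when its steps are shrunk and it is run for long enough \cite{ZY,Te}. They do not describe the path, and their sharp results do not cover the original step size.

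\noindent\textbf{This paper.} We run AdaBoost on $n$ noisy examples, with a fixed class of relevant weak learners hidden among $p$ irrelevant ones. We allow any shrinkage factor $\beta\in(0,1]$; the original algorithm is $\beta=1$. Our contributions are as follows.
\begin{enumerate}[(i).]
\item On the scale of $n/(2\log p)$ rounds, the weight of a training example converges to a non-linear diffusion. This gives the limiting training loss, weight distribution and test error, uniformly over a very long horizon (Theorem \ref{thm:path}).
\item The margin settles at $\sqrt{1-\beta/2}$ times the maximum (Theorem \ref{thm:margin}). The constant does not depend on the distribution or on the relevant class. So the max-$\ell_1$-margin classifier is not the limit of the original algorithm on these data.
\item Long after interpolation, AdaBoost predicts like the \emph{least-squares} fit in the relevant class (Theorem \ref{thm:error}). For a rich class this is the Bayes rule, and the learning curve shows a double descent in the number of rounds (Corollary \ref{cor:bayes}).
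\item The weights settle to Gamma laws with explicit parameters (Proposition \ref{prop:limit}). This shape was reported in simulations by Caprile, Furlanello and Merler \cite{CFM}.
\end{enumerate}
The simplest case is a matrix of independent signs with $\beta=1$. There the weights, scaled to have mean one, become standard exponential. The margin is asymptotic to $\sqrt{\log p/n}$, while the maximum is asymptotic to $\sqrt{2\log p/n}$.

Our regime differs from that of \cite{LS}: $p$ is superpolynomial in $n$. We do not treat proportional $p$, or infinitely many rounds at fixed $n$.

\noindent\textbf{Organization.} Section \ref{sec:setup} gives the model and Section \ref{sec:main} the results. Section \ref{sec:lit} covers further literature, Section \ref{sec:sketch} outlines the proof, and Section \ref{sec:disc} lists open problems. Complete proofs are in the Appendix.

\section{Formal Setup and Preliminaries}\label{sec:setup}

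We observe $n$ independent copies of $(x,\xi,y)$. The pair $(x,y)$, with $y\in\{\pm1\}$, has a fixed distribution. The vector $\xi\in\{\pm1\}^p$ is uniform and independent of $(x,y)$. There are two kinds of weak learners. The \emph{relevant} ones form a fixed finite class $\cH_0$ of $\{\pm1\}$-valued functions of $x$, closed under negation and possibly empty. The \emph{irrelevant} ones are $\xi_1,\dots,\xi_p$. As in the matrix formulation of \cite{RDS,RSD}, learners receive nonnegative coefficients, and we do not add the negations $-\xi_j$ to the list.

The \emph{type} of an example is $s=(yh(x))_{h\in\cH_0}$. It has a law $\pi$ with finite support $S$. Let $\cV=\{yf(x):f\in\operatorname{span}\cH_0\}$, viewed as a space of functions on $S$. Define
\[
f_\star=\argmin_{f\in\operatorname{span}\cH_0}\E(y-f(x))^2,\qquad \mu(s)=1-yf_\star(x),\qquad \nu=\E(y-f_\star(x))^2 .
\]
Then $\mu$ is orthogonal to $\cV$ in $L^2(\pi)$, and $\nu=\E\mu^2=\E\mu$.

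\begin{assumption}\label{as:noise}
$\mu(s)>0$ for every $s\in S$.
\end{assumption}
This is a label noise condition. It holds if $\cH_0$ is empty. It also holds if $x$ takes finitely many values, $\cH_0$ spans all functions of $x$, and $0<\PP(y=1\mid x)<1$.

\begin{assumption}\label{as:dim}
$\log n/\log p\to0$ and $\log p/n\to0$. We fix a sequence $R=R_n\to\infty$ such that
\[
R^k\Big(\frac{\log n}{\log p}+\frac{\log p}{n}\Big)\to0\qquad\text{for every }k.
\]
\end{assumption}
Both assumptions are in force throughout. Put
\[
a=\sqrt{2\log p/n},\qquad \tau=ta^2 ,
\]
where $t$ counts rounds. Our results hold for $\tau\le e^R$. If $\log p=n^\eta$ with $0<\eta<1$, we may take $R=(\log n)^2$, and the horizon exceeds every polynomial in $n$. The horizon can be taken far past interpolation, meaning $e^R\gg\log n$, whenever $(\log n)^{1+\eta}\le\log p\le n^{1-\eta}$.

\noindent\textbf{Boosting algorithm.} For $q\in\mathbb R^n$, write $\av q$ for the average of its entries and $\|q\|=\av{q^2}^{1/2}$. Operations on vectors act entrywise. Fix $\beta\in(0,1]$ and start from $F_0=0$. In round $t\ge0$:
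\begin{enumerate}[(a)]
\item Form the weights $w_t=e^{\ell_t-yF_t}\in\mathbb R^n$, where $\ell_t=-\log\av{e^{-yF_t}}$. Thus $\av{w_t}=1$.
\item Select the learner $h_t$ whose column $z_t=yh_t\in\{\pm1\}^n$ has the largest edge $\gamma_t=\av{w_tz_t}$. Ties are broken by a fixed order.
\item Set $\alpha_t=\beta\artanh\gamma_t$ and $F_{t+1}=F_t+\alpha_th_t$.
\end{enumerate}
We write $yF_t=\phi_t(s)+v_t$, where $\phi_t\in\cV$ comes from the relevant learners and $v_t$ from the irrelevant ones. The test error of $\operatorname{sign}F_t$ is $\Err(F_t)$. The margin of $F_t$ and the max-$\ell_1$-margin are
\[
\mg(F_t)=\frac{\min_i (yF_t)_i}{\sum_{r<t}\alpha_r},\qquad
\kappa_n=\max_{\sum_h|\theta_h|\le1}\ \min_i\Big(y\sum_h\theta_hh\Big)_i .
\]

\section{Main Results}\label{sec:main}

All limits in $n$ are in probability.

\subsection{Margin and test error after interpolation}

\begin{theorem}\label{thm:margin}
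We have $\kappa_n/a\to\nu^{-1/2}$, also if the maximum is restricted to $\theta\ge0$. If $\tau_n/\log n\to\infty$, then
\[
\sup_{\tau_n\le ta^2\le e^R}\Big|\frac{\mg(F_t)}{\kappa_n}-\sqrt{1-\beta/2}\,\Big|\to0 .
\]
\end{theorem}

For the original algorithm the ratio is $1/\sqrt2$, strictly between the worst-case guarantee $1/2$ and the optimum. It tends to one as $\beta\to0$, in agreement with \cite{Te,LS}.

\begin{theorem}\label{thm:error}
Fix $\eta>0$. With probability tending to one, the training error is zero for all $t$ with $(1+\eta)(\nu/\beta)\log n\le ta^2\le e^R$. If $f_\star(x)\neq0$ almost surely and $\tau_n\to\infty$, then
\[
\sup_{\tau_n\le ta^2\le e^R}\big|\Err(F_t)-\PP(yf_\star(x)<0)\big|\to0 .
\]
\end{theorem}

In its first rounds, AdaBoost minimizes the exponential loss over the relevant class, as the statistical view of \cite{FHT} predicts. Theorem \ref{thm:error} shows that it later moves to the least-squares rule.

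\subsection{The non-linear diffusion}

Both theorems come from the following equation.

\begin{definition}
Let $s\sim\pi$ and let $B$ be an independent Brownian motion. A solution of the \emph{boosting diffusion} is a process $\bar v$ with $\bar v_0=0$ and
\begin{equation}\label{eq:sde}
d\bar v_\tau=\beta\bar w_\tau\,d\tau+\beta\sqrt{m_\tau}\,dB_\tau,\qquad
\bar w_\tau=e^{\bar\ell_\tau-\bar\phi_\tau(s)-\bar v_\tau},
\end{equation}
where the following functions of $\tau$ are continuous:
\[
\bar\phi_\tau=\argmin_{\phi\in\cV}\E e^{-\phi(s)-\bar v_\tau},\qquad
\bar\ell_\tau=-\log\E e^{-\bar\phi_\tau(s)-\bar v_\tau},\qquad m_\tau=\E\bar w_\tau^2 .
\]
We put $\sigma_\tau^2=\beta^2\int_0^\tau m_u\,du$.
\end{definition}

When $\cH_0$ is empty and $\beta=1$, this is the logistic equation $d\bar w=\bar w(m-\bar w)\,d\tau-\sqrt m\,\bar w\,dB$ with $m=\E\bar w^2$.

\begin{proposition}\label{prop:limit}
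Equation \eqref{eq:sde} has a unique solution. As $\tau\to\infty$, the law of $\bar w_\tau$ given $s$ converges to the Gamma law with shape $(2/\beta-1)\mu(s)$ and rate $(2/\beta-1)\nu$. Moreover $m_\tau\to m_\star:=[(1-\beta/2)\nu]^{-1}$, and
\[
\bar\ell_\tau=\frac{\beta\tau}\nu+O(1),\qquad
\bar\phi_\tau=\frac{\beta\tau}\nu\,yf_\star(x)+O(1),\qquad
\sigma_\tau^2=\beta^2m_\star\tau+O(1).
\]
\end{proposition}

\subsection{The whole trajectory}

Let $\Phi$ be the standard normal distribution function, and define the limiting learning curve
\[
\Err_\star(\tau)=\E\,\Phi\big(-\bar\phi_\tau(s)/\sigma_\tau\big).
\]

\begin{theorem}\label{thm:path}
Fix $\tau_0>0$. The following hold uniformly over rounds $t$ with $\tau=ta^2\in[\tau_0,e^R]$.
\begin{enumerate}[(i)]
\item The bounded Lipschitz distance between the empirical law of $(s,\log w_t)$ and the law of $(s,\log\bar w_\tau)$ tends to zero.
\item $\displaystyle|\ell_t-\bar\ell_\tau|+\max_s|\phi_t(s)-\bar\phi_\tau(s)|+\Big|a\sum_{r<t}\alpha_r-\beta\int_0^\tau\sqrt{m_u}\,du\Big|=o(\tau)$.
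\item If $f_\star(x)\ne0$ almost surely, then $\Err(F_t)-\Err_\star(\tau)\to0$.
\item The number of distinct learners in $F_t$ is $(1+o(1))t$.
\end{enumerate}
\end{theorem}

By Proposition \ref{prop:limit}, for large $\tau$,
\[
\Err_\star(\tau)=\E\,\Phi\Big(-yf_\star(x)\sqrt{(1-\beta/2)\tau/\nu}+O(\tau^{-1/2})\Big).
\]
The square root equals $\sqrt t$ times the limiting margin of Theorem \ref{thm:margin}. So in this model the attained margin sets the speed at which the test error approaches its limit, and has no effect on the limit itself. The relevant part of the vote grows like $\tau$ and the fitted noise only like $\sqrt\tau$. This is a precise form of the averaging proposed in \cite{WOBM}.

\begin{corollary}\label{cor:bayes}
Suppose that $x$ takes finitely many values, $\cH_0$ spans all functions of $x$, and $\PP(y=1\mid x)\notin\{0,\frac12,1\}$. Then $\Err_\star(\tau)$ exceeds the Bayes error for every $\tau\in(0,\infty)$, and tends to it both as $\tau\downarrow0$ and as $\tau\to\infty$. AdaBoost is Bayes consistent along any sequence of rounds with $ta^2\to\infty$ and $ta^2\le e^R$, including those at which it interpolates.
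\end{corollary}

\section{Related Literature}\label{sec:lit}

\noindent\textbf{Dynamics of AdaBoost.} The weights were studied as a deterministic dynamical system in \cite{RDS}. Wang \cite{Wa} recently showed that they need not approach a cycle. That small, nearly constant edges give a margin of about half the edge is due to \cite{RW,RSD}. What we add is the value of the edge, which depends on the fluctuations of the weights. Tight distribution-free bounds on the test error appear in \cite{Ho}.

\noindent\textbf{Exact learning curves.} Dynamical mean-field theory describes gradient methods on random data \cite{CCM}. Tiomoko \cite{Ti} gives exact curves for boosting with linear and randomized base learners. That paper also treats greedy least-squares boosting with $\log p\asymp n$ for a fixed number of rounds, and explains that the step size scales the noise injected by a randomized learner. In our setting the learner is deterministic and the number of rounds diverges. A squared hinge loss appears in the analysis of the max-$\ell_1$-margin classifier in \cite{SDY}; under Assumption \ref{as:noise} its minimizer is $f_\star$.

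\noindent\textbf{Probabilistic tools.} Equation \eqref{eq:sde} is a time-changed Brownian motion with a normal constraint in law, in the sense of \cite{BCCH}, and our uniqueness proof uses the convexity argument familiar from that theory. The Gamma law comes from Dufresne's identity \cite{Du}. Our uniform bound on edges uses $\varepsilon$-nets as in the theory of random polytopes \cite{Vu}; see also \cite{GKKMR}.

\section{Proof Sketch for Theorem \ref{thm:path}}\label{sec:sketch}

\noindent\textbf{Step 1: The best new column.} A column selected for the first time behaves like a vector of independent signs with mean $aw_t/\|w_t\|$. Its edge is about $a\|w_t\|$. The step therefore gives each example a drift $\beta a^2w_t$ and a noise of variance $\beta^2a^2\|w_t\|^2$, which suggests \eqref{eq:sde}.

\noindent\textbf{Step 2: A formula for the weights.} The reciprocal weights satisfy a linear recursion. Solving it shows that a weight forgets the remote past, and is essentially a decreasing function of each noise variable.

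\noindent\textbf{Step 3: The key step, reuse is rare.} The weights depend on the columns already selected, so Step 1 says nothing about a second selection. By the monotonicity in Step 2, the noise in an old column can only lower its edge. Its drift cannot supply the full edge either, because the weights have changed in the meantime. Hence a noticeable amount of reuse could not produce the decrease in loss that the step size of AdaBoost guarantees.

\noindent\textbf{Step 4: Passing to the limit.} Every subsequential limit solves \eqref{eq:sde}, either from time zero or from time $-\infty$. Two solutions with the same noise approach each other. This identifies the limit and keeps errors from accumulating.

\section{Discussion}\label{sec:disc}

We have solved a model in which the original AdaBoost interpolates noisy data, generalizes optimally, and misses the maximum margin by a universal factor. Three questions remain. (a) Does the ratio $1/\sqrt2$ persist as $t\to\infty$ with $n$ fixed? (b) What is the limit when $p$ is proportional to $n$, where we expect reuse to be frequent? (c) Do the results hold for correlated irrelevant learners, such as trees, or for lists closed under negation? Our proof uses that the coefficient of each $\xi_j$ never decreases.

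\appendix
\section{Main Proofs}

\subsection{Conventions and the Profile Loss}

Put $c_\beta=1/\beta-1/2$ and $L=\log n+R$. A quantity is \emph{negligible}, and is written $\nn$, if it is bounded by a deterministic sequence that is $O(R^{-k})$ for every $k$. By Assumption \ref{as:dim}, $a$ and $L/\log p$ are negligible. So are positive powers of negligible quantities, and their products with powers of $R$. We work on the event that the type frequencies are $\pi+\nn$. The letters $c,C$ denote positive constants, $1_s$ is the indicator of type $s$, and $|\theta|$, $|\theta|_1$ are the Euclidean and $\ell_1$ norms.

A step $\alpha$ on a learner with edge $\gamma$ multiplies the loss by $\cosh\alpha-\gamma\sinh\alpha$. Hence
\begin{equation}\label{eq:drop}
\ell_{t+1}-\ell_t\ge\beta\gamma_t^2/2,\qquad
\ell_{t+1}-\ell_t\ge\alpha_t\gamma_t-\alpha_t^2/2\ge(c_\beta-C\alpha_t^2)\alpha_t^2 .
\end{equation}
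The second bound remains true if the step is shortened.

For $P\in(0,\infty)^S$ define the profile loss
\[
\Psi(P)=\min_{\phi\in\cV}\ \log\sum_sP_se^{-\phi(s)} .
\]
Since $\mu>0$ is orthogonal to $\cV$, every nonzero $\phi\in\cV$ takes both signs. So the objective is coercive and has a positive definite Hessian. Let $\sT(P)$ be the probability vector proportional to $Pe^{-\phi}$ at the minimizer. As a function of $\log P$, $\Psi$ is smooth and convex with gradient $\sT(P)$.

Let $P$ range over a compact set. If the probability vector $\mathsf p\propto Pe^{-\phi}$ gives every member of $\cH_0$ an edge at most $\gamma$, and $\gamma$ is small, then convexity gives
\begin{equation}\label{eq:prof}
|\log\mathsf p-\log\sT(P)|\le C\gamma,\qquad \log\sum_sP_se^{-\phi(s)}\le\Psi(P)+C\gamma^2 .
\end{equation}
For all $P$, Jensen's inequality with $\bar{\mathsf p}=\pi\mu/\nu$ gives
\begin{equation}\label{eq:jensen}
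\Psi(P)\ge\sum_s\bar{\mathsf p}_s\log(P_s/\bar{\mathsf p}_s).
\end{equation}

\subsection{Uniqueness and Long-Time Behavior of the Diffusion}

In this subsection we drop the bars and use the clock $\chi=\sigma_\tau^2$. With $K=\beta\tau$, $G=\ell-\phi$ and a time-changed Brownian motion, \eqref{eq:sde} reads
\begin{gather}
w=e^{G(s)-v},\qquad dv=w\,dK+dB,\qquad \E w=1,\qquad \E[w\psi]=0\ \ (\psi\in\cV),\label{eq:clock}\\
m\,dK=d\chi/\beta.\label{eq:work}
\end{gather}
The first two equations in \eqref{eq:clock} have the explicit solution
\begin{equation}\label{eq:explicit}
\frac1{w_\chi}=\frac{e^{B_\chi-B_{\chi_0}-G_\chi+G_{\chi_0}}}{w_{\chi_0}}+\int_{\chi_0}^\chi e^{B_\chi-B_r-G_\chi+G_r}\,dK_r .
\end{equation}
Let $P_s=\E[e^{-v}1_s]$. It\^o's formula gives $d\log P_s=d\chi/2-(\E[w^21_s]/\E[w1_s])\,dK$. Since $\ell=-\Psi(P)$ and $\sT_s(P)=\E[w1_s]$, \eqref{eq:clock} implies
\begin{equation}\label{eq:ell}
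d\ell=m\,dK-d\chi/2 .
\end{equation}
So, given \eqref{eq:clock}, equation \eqref{eq:work} is equivalent to $d\ell=c_\beta\,d\chi$.

Suppose that $K$ is Lipschitz, that it increases by at least one over intervals of some fixed length, and that for some $g>0$
\begin{equation}\label{eq:growth}
g(\chi-r)-C\le G_\chi(s)-G_r(s)\le C(1+\chi-r)\qquad(r\le\chi).
\end{equation}
Then \eqref{eq:explicit} bounds $w_\chi$ by $C$ times the exponential of the oscillation of $B$ on a bounded interval. It also bounds $1/w_\chi$ by $C\sup_re^{B_\chi-B_r-g(\chi-r)/2}$. So all moments of $w_\chi$ and $\log w_\chi$ are bounded uniformly in $\chi$. This applies when $v_0=0$, and when $\chi_0=-\infty$ and the first term of \eqref{eq:explicit} is omitted.

Let $\omega$ be given by \eqref{eq:explicit} with $\chi_0=-\infty$, $K=c_\beta\nu\chi$ and $G=c_\beta\mu\chi$. Dufresne's identity \cite{Du} states that $2/\int_0^\infty e^{B_u-gu}du$ is Gamma with shape $2g$ and rate one. So, given $s$, $\omega_\chi$ is Gamma with shape $2c_\beta\mu(s)$ and rate $2c_\beta\nu$. Then $\E[\omega\mid s]=\mu/\nu$ and $\E\omega^2=m_\star=1/(\beta c_\beta\nu)$. Thus $\omega$ is a stationary solution of \eqref{eq:clock}--\eqref{eq:work}.

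\begin{lemma}\label{lem:sde}
(i) On any interval starting at $0$ there is a unique solution of \eqref{eq:clock}--\eqref{eq:work} with $v_0=0$. It satisfies $K_\chi=c_\beta\nu\chi+O(1)$ and $G_\chi=c_\beta\mu\chi+O(1)$, and $w_\chi-\omega_\chi\to0$ in every $L^k$ as $\chi\to\infty$.

(ii) A solution on $(-\infty,0]$ that is given by \eqref{eq:explicit} with $\chi_0=-\infty$, and satisfies \eqref{eq:growth} and $c\le dK/d\chi\le C$, equals $\omega$.
\end{lemma}

\begin{proof}
Take two solutions $w,w'$ with the same noise. Let $Y$ be the component of $\log(w/w')$ orthogonal to $\cV$. The difference $\ell-\ell'$ is constant, and $w,w'$ are orthogonal to $\cV$. Hence $dY=-(w\,dK-w'dK')$, and
\begin{equation}\label{eq:mono}
\tfrac12\,d\,\E Y^2=-\E\Big[w\log\frac w{w'}\Big]dK-\E\Big[w'\log\frac{w'}w\Big]dK'\le0 ,
\end{equation}
because both expectations are relative entropies. If $Y=0$, then $w=w'e^\psi$ with $\psi\in\cV$, and $\E[(w-w')\psi]=0$ forces $\psi=0$. This proves uniqueness.

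For local existence, set $\dot K=1/(\beta m)$ and $\dot G=c_\beta-\dot\phi$, where $\dot\phi\in\cV$ solves $\E[w\psi\dot\phi]=-\dot K\,\E[w^2\psi]$ for all $\psi\in\cV$. By \eqref{eq:explicit}, this defines a contraction on continuous pairs $(\dot K,\dot G)$ over a short interval. The length of the interval depends only on moment bounds for the initial weight and on a lower bound for its conditional means. By It\^o's formula, $\E[w\psi]$ and $\E w-1$ solve a homogeneous linear system, so they stay zero.

For a priori bounds take $w'=\omega$, and write $\log w=\log\omega+Y+\psi_\chi$ with $\psi_\chi\in\cV$. By \eqref{eq:mono}, $\E Y^2$ is bounded. Since $\E[\log w\mid s]\le-\log\pi_s$, $\psi_\chi$ is bounded above. Since $\E[\mu\psi_\chi]=0$, it is bounded. So $\E[\log w\mid s]=O(1)$, that is,
\[
G_\chi(s)=\int_0^\chi\E[w\mid s]\,dK+O(1).
\]
Pairing with $\mu$ gives $K=\nu\ell+O(1)$. Pairing with $\cV$ shows that the projection of $G$ on $\cV$ is bounded; its orthogonal component is $\ell\mu$. These are the stated bounds on $K$ and $G$. As $m\ge1$, $K$ is Lipschitz. We obtain uniform moment bounds, and hence global existence.

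By \eqref{eq:mono}, $\int\E[\omega\log(\omega/w)]\,d\chi<\infty$. By Pinsker's inequality and the moment bounds, $\E Y^2\to0$ along a sequence of times. In case (i) monotonicity gives $\E Y^2\to0$. Then $\E[(w-\omega)\psi_\chi]=0$ gives $\psi_\chi\to0$, and the convergence follows. In case (ii) the sequence can be taken to tend to $-\infty$, and monotonicity gives $Y\equiv0$.
\end{proof}

Proposition \ref{prop:limit} follows on substituting $\tau=K/\beta$.

\subsection{The Law of a Newly Selected Column}

Let $I(b)=\frac{1+b}2\log(1+b)+\frac{1-b}2\log(1-b)$. Then $b^2/2\le I(b)\le\min(b^2,b^2/2+b^4)$. Put $\mathsf h=\log p-C_1(\sqrt{\log p}+\log n)$ for a large constant $C_1$. Given positive weights $w$ with $\av w=1$, define $\lambda>0$ and $b\in(0,1)^n$ by
\[
b=\tanh(\lambda w),\qquad n\av{I(b)}=\mathsf h .
\]
Then $\|b\|\le a$ and $I(b)\le\lambda wb$. By convex duality, $b$ maximizes $\av{wb'}$ subject to $n\av{I(b')}\le\mathsf h$. We write $\lambda_t,b_t$ when $w=w_t$. Let $\mathbf P_b$ be the law of independent signs with means $b$, and let $\gamma(w)$ be the largest edge under $w$.

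A round is \emph{fresh} if it selects an irrelevant learner for the first time. Let $\cF_t$ be generated by the types and by the learners and columns selected before round $t$. We consider at most $T=n^2e^{3R}$ rounds.

\begin{lemma}\label{lem:tilt}
With probability tending to one, every $w$ satisfies $\gamma(w)\ge(1-\nn)\av{wb}$, and consequently
\begin{align}
\gamma(w)&\ge(1-\nn)\,a\av{wq}/\|q\|&&\text{if }0\le q\le CR\|q\|,\label{eq:edge}\\
\av{w1_A}&\le C(\gamma(w)/a)\big(\av{1_A}^{1/2}+a\big)&&\text{for all }A\subset[n].\label{eq:ui}
\end{align}
Moreover, there are events $\mathcal G_t\in\cF_{t+1}$, which all hold with probability tending to one, and $\Delta=O(\sqrt{\log p}+L)$, such that for $t\le T$ and all $z$,
\begin{equation}\label{eq:dom}
\PP(\mathcal G_t,\ t\text{ is fresh},\ z_t=z\mid\cF_t)\le e^{\Delta}\,\mathbf P_{b_t}(z).
\end{equation}
\end{lemma}

\begin{proof}
The log-likelihood ratio of $\mathbf P_b$ to $\mathbf P_0$ is $\Lambda(z)=\mathsf h+n\lambda\av{w(z-b)}$. Under $\mathbf P_b$ its variance is $n\av{(\lambda w)^2/\cosh^2(\lambda w)}\le C\mathsf h$. So $\mathbf P_b(|\Lambda-\mathsf h|\le D_0)\ge1/2$ for some $D_0=C\sqrt{\log p}$. The halfspace $\mathcal A(w)=\{\Lambda\ge\mathsf h-D_0\}$ therefore satisfies
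\[
n^3/p\le\tfrac12e^{-\mathsf h-D_0}\le\mathbf P_0(\mathcal A(w))\le e^{-\mathsf h+D_0}.
\]
The $\varepsilon$-net theorem \cite{BEHW} states that, in a class of VC dimension $d$, a sample of size at least $C\varepsilon^{-1}(d\log(2/\varepsilon)+\log n)$ meets every set of measure at least $\varepsilon$, with probability at least $1-1/n$. Halfspaces have $d=n+1$. So, with that probability, every $\mathcal A(w)$ contains an irrelevant column.

Since $n\lambda\av{wb}\ge\mathsf h$, this gives $\gamma(w)\ge(1-D_0/\mathsf h)\av{wb}$. For \eqref{eq:edge}, compare $b$ with $b'=(1-\nn)aq/\|q\|$. For \eqref{eq:ui}, enlarge $A$ if necessary so that $\av{1_A}\ge a^2$, and take $b'=a1_A/(2\|1_A\|)$.

Let $\mathcal G_t$ be the event that $\{z:\av{w_rz}\ge\gamma_r\}\subset\mathcal A(w_r)$ for all $r\le t$. It holds on the event above. Given $\cF_t$, the unselected columns are independent. Each is uniform on a set containing $\{z:\av{w_rz}<\gamma_r\text{ for all }r<t\}$. On $\mathcal G_{t-1}$ this set has measure at least $1-Te^{-\mathsf h+D_0}\ge1/2$. So the left side of \eqref{eq:dom} is at most
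\[
2p\,\mathbf P_0(z)\,1\{z\in\mathcal A(w_t)\}\le2pe^{-\mathsf h+D_0}\,\mathbf P_{b_t}(z).\qedhere
\]
\end{proof}

In a fresh round we split the column as $z_t=\zeta_t+d_t$, using extra randomness that is added to the filtration. Independently in each coordinate, $\zeta_t=-1$ if $z_t=-1$, and $\zeta_t=1$ with probability $1/(1+b_t)$ if $z_t=1$. Thus $d_t\in\{0,2\}^n$. Under $\mathbf P_{b_t}$ the vector $\zeta_t$ is uniform and $d_t$ has mean $b_t$. For a learner $j$, we write $r_j$ for the round of its first selection, and $z_j,\zeta_j,d_j,b_j$ for the vectors of that round.

\begin{lemma}\label{lem:lln}
With probability tending to one, the following hold.
\begin{enumerate}[(a)]
\item For each $t\le T$, let $O(T)$ many $\cF_t$-measurable vectors $q$ be prescribed. If $t$ is fresh, each of them satisfies $|\av{q(z_t-b_t)}|+|\av{q\zeta_t}|\le\nn\,a\|q\|$.
\item For every set $J$ of at most $R^2/a^2$ fresh rounds, and every $\theta\in[0,1]^J$ with $|\theta|\le R$, we have $\av{|\sum_{r\in J}\theta_r(d_r-b_r)|}\le\nn$.
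\item Let a family of at most $\exp(CR^2L/a^2)$ pairs $(J,f)$ be prescribed, where $|J|\le R^2/a^2$ and $f$ is a function of a type and of signs indexed by $J$. Whenever all rounds in $J$ are fresh,
\[
\av{f(s,\zeta_J)}\le\av{\log\bE[e^f\mid s]}+\nn .
\]
Here, under $\bE$, the type has law $\pi$ and the signs are independent and uniform. If $|f|\le R^C$, then also $\av f=\bE f+\nn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:dom}, Hoeffding's inequality and a union bound, since $(\Delta+\log T)/(na^2)$ is negligible.

For (b), fix $J$ and $\theta$, and let $Z$ be the sum. Under $\mathbf P_b$, a coordinate of $e^{\pm\theta_r(d-b)}$ has mean at most $e^{C\theta_r^2b}$. Apply \eqref{eq:dom} successively. On the event that the rounds in $J$ are fresh and their $\mathcal G_r$ hold, the variable $\exp\big(n\av{\log\cosh Z-C\sum_r\theta_r^2b_r}\big)$ has expectation at most $e^{\Delta|J|}$. Take a union bound over $J$, and over $\theta$ rounded to multiples of $n^{-3}$. Since $\av{b_r}\le a$, we get
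\[
\av{\log\cosh Z}\le CaR^2+CR^2(\Delta+L)/(na^2)=\nn ,
\]
which implies (b).

For (c), on the same event the law of $(\zeta_r)_{r\in J}$ is at most $e^{\Delta|J|}$ times the uniform law. Apply Markov's inequality to $e^{n\av f}$, and take a union bound. For the last claim, apply the first to $\pm uf$, where $u$ is the square root of the negligible error.
\end{proof}

From now on we work on the events of Lemmas \ref{lem:tilt} and \ref{lem:lln}, and the argument is deterministic. The vectors used in (a) are $1$, $w_t$, the earlier $b_r$, and the vectors $\hW_t1_s$ and $Z$ of Section \ref{sec:rare}, which are indexed by a starting round.

\subsection{A Formula for the Weights}

Put $\delta=R^{-10}$ and $\epsilon=R^{-40}$, and let $\Gamma$ be a constant chosen below. An irrelevant round is \emph{regular} if it is fresh and $\gamma_t\le\Gamma a$. All other irrelevant rounds are \emph{irregular}. Define
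\[
\chi_t=\sum_{r<t\text{ irrelevant}}\alpha_r^2,\qquad k_r=\alpha_r\lambda_r,\qquad K_t=\sum_{r<t\text{ regular}}k_r,\qquad G_t=\ell_t-\phi_t .
\]
Thus $w_t=e^{G_t-v_t}$. We call $\chi_t$ the clock, and measure the length of a stretch of rounds by it.

By \eqref{eq:edge} with $q=1$, every round has $\gamma_t\ge a/2$. In a regular round, $\lambda_t\gamma_t\ge(1-\nn)\mathsf h/n$ gives $\lambda_t\ge ca$. By \eqref{eq:ui}, a fraction $c$ of the weights exceeds $1/2$, so $\|b_t\|\le a$ gives $\lambda_t\le Ca$. Therefore
\begin{equation}\label{eq:sizes}
\alpha_t\ge\beta a/2\ \text{ always},\qquad \alpha_t\asymp\lambda_t\asymp a\ \text{ and }\ k_t\asymp\alpha_t^2\ \text{ in regular rounds}.
\end{equation}

We follow the run up to clock $e^{2R}$. This takes at most $T$ rounds: by \eqref{eq:sizes}, $\ell_t\le C+\max_iv_t[i]\le Ce^{2R}/a$, and each round raises $\ell$ by at least $ca^2$.

Before the first irrelevant round, the algorithm is greedy coordinate descent on a function that is strongly convex on the relevant sublevel set. By \eqref{eq:drop} it converges linearly, so this phase lasts $O(\log(1/a))$ rounds. In the first irrelevant round the weights are bounded, and Lemma \ref{lem:lln}(a) gives $\gamma_t\le(1+o(1))a\|w_t\|$. By \eqref{eq:prof}, $w_t=\bar w_0+o(1)$. So this round is regular, provided that $\Gamma^2>m_0$.

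\medskip\noindent\textbf{Two conditions.} Let $\theta(r,t)$ be the vector of coefficients added in the irregular rounds in $[r,t)$, and let $M(r,t)$ be the sum of their squared steps. Let $C_0\ge1$ exceed by one the oscillations of $K_\chi-c_\beta\nu\chi$ and of $G_\chi(s)-c_\beta\mu(s)\chi$ in Lemma \ref{lem:sde}(i). Put $H=2+8C_0/(c_\beta\min\mu)$. We shall prove that the following never fail.
\begin{enumerate}
\item[(A)] If $r$ is regular, $t>r$ and $\chi_{t-1}-\chi_r\le\delta$, then $M(r,t)+|\theta(r,t)|^2<\epsilon$.
\item[(B)] If $r<t$ are regular and $\chi_t-\chi_r\le H$, then $K_t-K_r$ and $G_t-G_r$ are within $C_0$ of $c_\beta\nu(\chi_t-\chi_r)$ and $c_\beta\mu(\chi_t-\chi_r)$, respectively.
\end{enumerate}
Until this is proved, we consider the run only up to the first failure. If (A) fails first, we shorten the offending step so that the largest of the sums in (A) equals $\epsilon$. The state at the moment of failure is included in what follows, since only earlier values of $G$ are used.

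By (A), regular rounds are $\epsilon$-dense in the clock. In a stretch of length at most $3R$, the irregular rounds have
\begin{equation}\label{eq:irr}
M\le CR\epsilon/\delta,\qquad|\theta|\le CR\sqrt\epsilon/\delta=o(1).
\end{equation}
By (B), the bounds \eqref{eq:growth} hold along regular rounds, with $g=c_\beta\min\mu/2$ and with constants that do not depend on $\Gamma$.

\medskip\noindent\textbf{Schedules.} The \emph{schedule} of a stretch lists, for each of its irrelevant rounds, whether it is regular, its step, and the round in which its learner was first selected. For regular rounds it also lists $\log k_r$ and the increments of $G$. After rounding to a fixed negative power of $n$, there are at most $\exp(R^2L/a^2)$ schedules for stretches of length $O(R)$. All functions to which we apply Lemma \ref{lem:lln}(c) are determined by a schedule, and change negligibly under rounding once indicators are replaced by Lipschitz cutoffs. We may therefore apply it with the \emph{actual} schedule, which is held fixed under $\bE$.

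\medskip\noindent\textbf{Decomposition.} Let $j(r)$ be the learner selected in round $r$. Write $v_t=X_t+A_t$ and $X_t=N_t+\rho_t+D_t$, where, with sums over $r<t$,
\[
N_t=\sum_{\text{irrelevant}}\alpha_r\zeta_{j(r)},\quad
\rho_t=\sum_{\text{regular}}\alpha_r(d_r-b_r),\quad
D_t=\sum_{\text{irregular}}\alpha_rd_{j(r)},\quad
A_t=\sum_{\text{regular}}\alpha_rb_r .
\]
Both $D$ and $A$ are nondecreasing in $t$. On a stretch of length $l\in[1,3R]$, the oscillations satisfy
\begin{equation}\label{eq:osc}
\mathbf P(\osc N>u)\le Ce^{-cu^2/l},\qquad\av{\osc\rho}\le\nn,\qquad\av{\osc D}\le CR\epsilon/\delta ,
\end{equation}
where $\mathbf P$ is the probability belonging to $\bE$.

For the first bound, the coefficient vector of $N$ increases coordinatewise, by a total of squared norm at most $Cl$. Its path can therefore be covered by $1+Cl/u^2$ balls of radius $u$. Now use the tail form of Dudley's inequality \cite[Section 8.1]{Ve}. The constants do not depend on $\Gamma$.

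For the second, cut the stretch into $i$ equal groups of regular rounds. On each group $A$ increases by a vector of norm at most $CR/i$, and $\rho+A$ is nondecreasing. Lemma \ref{lem:lln}(b) at the endpoints gives $\av{\osc\rho}\le i\nn+CR/\sqrt i$. Take $i$ of order $\min(\nn^{-1/2},a^{-1})$.

The third follows from $\av{d_j}\le2a$, \eqref{eq:sizes} and \eqref{eq:irr}.

\begin{lemma}\label{lem:rep}
Let $t_0$ be regular, and let $t\ge t_0$ with $\chi_t-\chi_{t_0}\le2\delta$. Put $W_t=e^{G_{t_0}-v_t}$ and
\begin{equation}\label{eq:Omega}
\frac1{\Omega_t}=1\{\chi_{t_0}\le R\}\,e^{N_t-G_{t_0}}+\sum_{\substack{r<t\ \mathrm{regular}\\ \chi_r\ge\chi_{t_0}-R}}k_re^{G_r-G_{t_0}+N_t-N_r}.
\end{equation}
Then $\av{|W_t-\Omega_t|\wedge R}\le CR^{-27}$. Outside a negligible fraction of the examples, $W_t\le(1+\nn)\Omega_t\le R$ for all such $t$. Under $\bE$, all moments of $\Omega_t$ and $\log\Omega_t$ are bounded, and $\bE\Omega_t^2\le\bar m$ for a constant $\bar m\ge m_0$ that does not depend on $\Gamma$.
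\end{lemma}

We fix $\Gamma=3\sqrt{\bar m}$.

\begin{proof}
The moment bounds follow as for \eqref{eq:explicit}, using \eqref{eq:osc}. For $\bar m$, keep only the last $H$ units of the clock, where $K$ increases by at least one by (B). If $\chi_{t_0}\le H$, keep the first term of \eqref{eq:Omega} instead.

Summing the increments of $e^{A_t}$ gives the exact identity
\begin{equation}\label{eq:exact}
\frac1{W_t}=e^{X_t-G_{t_0}}+\sum_{r<t\text{ regular}}\iota_rk_re^{G_r-G_{t_0}+X_t-X_r},\qquad
\iota_r=\frac{e^{\alpha_rb_r}-1}{k_rw_r}.
\end{equation}
Here $0<\iota_r\le2$, and $\iota_r=1+\nn$ where $w_r\le a^{-1/2}$.

Call the stretch appearing in \eqref{eq:Omega} the \emph{window}. Call an example \emph{typical} if, on the window, $\osc\rho$ is negligible, $\osc N\le\frac1{10}\log R$ on each unit stretch, and $w_r\le a^{-1/2}$ in all regular rounds. The first two properties fail on a negligible fraction, by \eqref{eq:osc} and Lemma \ref{lem:lln}(c). For the third, Markov's inequality gives $w_r\le a^{-1/4}$ at the first regular round of each unit stretch, outside a negligible fraction. Within the stretch the weight then grows by a factor at most $CR^{1/10}$, because $A$ and $D$ are nondecreasing.

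For a typical example, drop the terms of \eqref{eq:exact} that precede the window, and use that $D$ is nondecreasing. This gives $W_t\le(1+\nn)\Omega_t$. The terms from the last unit of the clock before $t_0$, or the first term if $\chi_{t_0}<1$, give $\Omega_t\le CR^{1/5}$.

It remains to bound the dropped terms, which exist only if $\chi_{t_0}>R$. Cut the past into blocks of length about $R$, numbered backwards from $t$. Let $Z_l$ be the positive part of $\osc X-gR/8$ on block $l$. Apply Lemma \ref{lem:lln}(c) to $c(\osc N-gR/8)_+$, whose exponential has mean $1+O(e^{-cR})$. With \eqref{eq:osc}, this gives $\av{Z_l}\le CR\epsilon/\delta$.

There are $O(R)$ dyadic scales in the past. So, outside a fraction $CR^2\epsilon/\delta=CR^{-28}$, we have $\sum_{l\le2^i}Z_l\le2^i$ for all $i$. For such an example, $X_t-X_r\le g(\chi_t-\chi_r)/2$ whenever $\chi_t-\chi_r\ge R$. By \eqref{eq:growth}, the dropped terms then sum to at most $Ce^{-gR/2}$. If the example is also typical, then $|\log(W_t/\Omega_t)|\le\osc D+\nn$, with the oscillation taken over the window. The third bound in \eqref{eq:osc} completes the proof.
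\end{proof}

\subsection{Irregular Rounds Are Rare}\label{sec:rare}

\begin{lemma}\label{lem:rare}
For large $n$, condition (A) is not the first to fail.
\end{lemma}

\begin{proof}
Suppose that it is. After shortening the last step, $M(t_0,t_1)+|\theta(t_0,t_1)|^2=\epsilon$ for some regular $t_0$, with $\chi_{t_1}-\chi_{t_0}\le2\delta$. For $t\in[t_0,t_1]$ write $\theta=\theta(t_0,t)$, $M_t=M(t_0,t)$ and
\[
V_t=\sum_j\theta_jz_j=V_t^\zeta+V_t^d,\qquad V_t^\zeta=\sum_j\theta_j\zeta_j,\qquad \bar b_t=\sum_j\theta_jb_j .
\]
By \eqref{eq:sizes}, $|\theta|_1\le C\epsilon/a$, and so $\|\bar b_t\|\le C\epsilon$. By Lemma \ref{lem:lln}(b), $\av{|V^d_t-\bar b_t|}\le\nn$. By the chaining argument for \eqref{eq:osc}, $\sup_t|V_t^\zeta|\le R\sqrt\epsilon$ outside a negligible fraction.

\medskip\noindent\textbf{Step 1: Removing the irregular steps.} Call an example \emph{alive} at $t$ if $W_re^{V_r}\le R$ and $V_r\ge-1$ for all $r\in[t_0,t]$. Put
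\[
\hW_t=W_te^{V_t}1_{\rm alive},\qquad P_s(t)=\av{W_t1_s},\qquad Q_s(t)=\av{\hW_t1_s}.
\]
The vector $\hW_t$ is $\cF_t$-measurable for each starting round $t_0$. Let $\hO_t$ be \eqref{eq:Omega} with $N$ replaced by $N-V^\zeta$, where $V^\zeta=0$ before $t_0$. It has the same moment bounds as $\Omega_t$.

Multiply \eqref{eq:exact} by $e^{-V_t}$. The terms with $r\le t_0$ are handled as in Lemma \ref{lem:rep}. They show that all but a negligible fraction of the examples stay alive. The terms with $r>t_0$ acquire an extra factor $e^{-V_r}$. For a typical example, they make up a share at most $\delta R$ of $1/\hO_t$. Since $\delta R^3\sqrt\epsilon=R^{-27}$, we obtain
\begin{equation}\label{eq:hat}
\av{|\hW_t-\hO_t\wedge R|}\le CR^{-27}=CR^{-7}\sqrt\epsilon .
\end{equation}

By \eqref{eq:ui} at $t_0$, $Q(t_0)=P(t_0)-\nn$. The total mass lost later through examples that cease to be alive is negligible, since each carries at most $2R$. Also $\bE(\hO_t-\Omega_{t_0})^2\to0$. With $m=\bE\Omega_{t_0}^2\le\bar m$, it follows from \eqref{eq:prof} that, uniformly in $t$,
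\begin{equation}\label{eq:Q}
c\le Q_s(t)=P_s(t_0)+o(1),\qquad\sT_s(Q(t))=(1+o(1))Q_s(t),\qquad\|\hW_t\|^2=m+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2: Monotonicity.} All increments of $N-V^\zeta$ have nonnegative coefficients. So $\hO_t$ is nonincreasing in every sign $\zeta_j$. For $u\in[0,1]$, let $\bE_u$ give the signs independent laws with means $-\tanh(u\theta_j)$. Then
\[
\bE[\hO_te^{-V_t^\zeta}\mid s]=\bE_1[\hO_t\mid s]\prod_j\cosh\theta_j .
\]
Call $j$ \emph{recent} if $r_j<t$, $\chi_{r_j}\ge\chi_{t_0}-1$, and $r_j$ is not an irregular round of $[t_0,t)$. For such $j$,
\begin{equation}\label{eq:stein}
\bE_u\big[\hO_t|_{\zeta_j=-1}-\hO_t|_{\zeta_j=1}\,\big|\,s\big]\ge ca .
\end{equation}
Indeed, $\zeta_j$ has coefficient at least $\beta a/2$ in every term of $1/\hO_t$ with $r\le r_j$, and in the first term when it is present. With probability at least $1/2$, these terms sum to at least $c$ and the whole sum is at most $C$. The density of $\bE_u$ is $1+O(\sqrt\epsilon)$ in $L^2$, so the same event has probability at least $1/3$ under $\bE_u$.

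Differentiating $\bE_u\hO_t$ in $u$ now gives
\[
\bE\big[\hO_t(e^{-V_t^\zeta}-1)1_s\big]\ge\tfrac12|\theta|^2\,\bE[\hO_t1_s]+ca\sum_{j\text{ recent}}\theta_j .
\]
Where $|V^\zeta|\le R\sqrt\epsilon$, we have $e^{-V}-1\ge(e^{-V^\zeta}-1)-(1+o(1))V^d$. By \eqref{eq:hat}, replacing $\hW$ by $\hO\wedge R$ in the first term costs $O(R^{-6}\epsilon)$. Since $P_s\ge\av{\hW e^{-V}1_s}$, Lemma \ref{lem:lln}(c) yields
\begin{equation}\label{eq:gain}
P_s(t)-Q_s(t)\ge\tfrac12Q_s(t)|\theta|^2+ca\sum_{j\text{ recent}}\theta_j-\av{\hW_t\bar b_t1_s}-o(\epsilon)\ge-C\epsilon .
\end{equation}
Monotonicity also gives $\bE[\hO_t^2V_t^\zeta1_s]\le0$. As $e^{-V}-e^{-2V}\le\min(V,1)$, the same replacement shows
\begin{equation}\label{eq:second}
\av{\hW_t^2(e^{-V_t}-e^{-2V_t})1_s}\le CR^2\epsilon .
\end{equation}

\medskip\noindent\textbf{Step 3: What the loss requires.} By \eqref{eq:drop},
\begin{equation}\label{eq:Pdrop}
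\Psi(P(t))\le-(\ell_t-\ell_{t_0})\le-c_\beta(\chi_t-\chi_{t_0})+o(\epsilon).
\end{equation}
Together with \eqref{eq:jensen}, \eqref{eq:Q} and \eqref{eq:gain}, this confines $P(t)$ and $Q(t)$ to a compact subset of $(0,\infty)^S$. Put $e_t=\max_s|\log(P_s(t)/Q_s(t))|$.

Apart from the negligible mass noted in Step 1, $Q$ changes only in regular rounds. In such a round $r$, Lemma \ref{lem:lln}(a) shows that $\log Q_s$ changes by $\alpha_r^2/2-\alpha_r\av{\hW_rb_r1_s}/Q_s+\nn a^2$. By convexity, $\Psi(Q)$ changes by at least
\[
\frac{\alpha_r^2}2-\alpha_r\sum_s\frac{\sT_s(Q)}{Q_s}\av{\hW_rb_r1_s}-\nn a^2 .
\]
The current weight of type $s$ is $e^{G_r(s)-G_{t_0}(s)}P_s(r)$. So \eqref{eq:prof} gives $\sT_s(Q)/Q_s=e^{G_r(s)-G_{t_0}(s)}(1+O(a+e_r))$. The sum over $s$ is therefore at most $(1+Ca+Ce_r)\av{w_re^{V_r}b_r1_{\rm alive}}$.

On living examples $w_r\le CR$, so $b_r=(1+\nn)\lambda_rw_r$ there. By \eqref{eq:second} and Lemma \ref{lem:tilt},
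\[
\av{w_re^{V_r}b_r1_{\rm alive}}\le\av{w_rb_r}+C\lambda_rR^2\epsilon\le(1+CR^2\epsilon)\,\alpha_r/\beta .
\]
We also have $\Psi(Q(t_0))\ge-\nn$ by \eqref{eq:prof}, and $\delta R^2\to0$. Summing over $r$ gives
\[
\Psi(Q(t))\ge-c_\beta(\chi_t-\chi_{t_0}-M_t)-C\delta\max_{r<t}e_r-o(\epsilon).
\]
Subtract this from \eqref{eq:Pdrop} and use convexity again:
\[
\sum_s\sT_s(Q(t))\log\frac{P_s(t)}{Q_s(t)}\le-c_\beta M_t+C\delta\max_{r<t}e_r+o(\epsilon).
\]
Each logarithm is at least $-C\epsilon$ by \eqref{eq:gain}. Hence $e_t\le C\epsilon+C\delta\max_{r<t}e_r$, and so $e_t\le C\epsilon$ throughout. By \eqref{eq:Q}, the last display becomes $\sum_s(P_s-Q_s)\le-c_\beta M_t+o(\epsilon)$. At $t=t_1$, \eqref{eq:gain} now gives
\begin{equation}\label{eq:key}
\tfrac12|\theta|^2+c_\beta M_{t_1}\le\sum_j\theta_j\Big(\av{\hW_{t_1}b_j}-ca\,1\{j\text{ recent}\}\Big)+o(\epsilon).
\end{equation}

\medskip\noindent\textbf{Step 4: No learner can supply it.} Put $\bar\gamma=a\sqrt m$. Every irrelevant round $t\in[t_0,t_1)$ has $\gamma_t\ge(1-o(1))\bar\gamma$. This is clear if $\gamma_t>\Gamma a$. Otherwise \eqref{eq:prof}, \eqref{eq:Q} and $e_t\le C\epsilon$ give $G_t=G_{t_0}+o(1)$, and we apply \eqref{eq:edge} with $q=\hW_t$.

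If the shortened step is below $3\beta\bar\gamma$, delete it from $\theta$ and $M_{t_1}$; this changes \eqref{eq:key} negligibly. Let $M^j$ be the contribution of learner $j$ to $M_{t_1}$. Each of its steps is at least $(1-o(1))\beta\bar\gamma$, so
\[
\tfrac12\theta_j^2+c_\beta M^j\ge(1-o(1))\bar\gamma\theta_j,\qquad\text{while}\qquad\av{\hW_{t_1}b_j}\le(1+o(1))\bar\gamma
\]
by Cauchy--Schwarz. We gain a constant factor in each of three cases.

\emph{If $j$ is recent}, the gain is the term $ca$ in \eqref{eq:key}.

\emph{If $r_j$ is an irregular round of $[t_0,t_1)$}, then its edge exceeds $\Gamma a\ge3\bar\gamma$. So $\theta_j\ge3\beta\bar\gamma$, and the first inequality improves to $(1+\beta-o(1))\bar\gamma\theta_j$.

\emph{If $\chi_{r_j}<\chi_{t_0}-1$}, let $Z=\sum\alpha_r\zeta_r$, over the regular $r<t_0$ with $\chi_r\ge\chi_{t_0}-1$. Lemma \ref{lem:lln}(a), applied to $b_j$ and to the partial sums of $Z$, gives $|\av{Zb_j}|\le\nn a$ and $\|Z\|^2\le1+o(1)$. By \eqref{eq:hat} and \eqref{eq:stein} with $u=0$, we have $\av{Z\hW_{t_1}}=\bE[Z\hO_{t_1}]+o(1)\le-c$. For a small constant $\eta>0$, it follows that
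\[
\av{\hW_{t_1}b_j}\le a\|\hW_{t_1}+\eta Z\|+\nn a\le(1-c)\bar\gamma .
\]

So the sum in \eqref{eq:key} is at most $(1-c)(\frac12|\theta|^2+c_\beta M_{t_1})$. Then $|\theta|^2+M_{t_1}=o(\epsilon)$, a contradiction.
\end{proof}

\subsection{Passage to the Limit}

\begin{lemma}\label{lem:limit}
Let $t_n$ be regular rounds before which (A) and (B) have not failed.

If $\chi_{t_n}$ converges, then $K$ and $G$, as functions of the clock along regular rounds up to $t_n$, converge uniformly to those of Lemma \ref{lem:sde}(i). If $\chi_{t_n}\to\infty$, their increments converge to those of $\omega$, uniformly on bounded stretches ending at $t_n$.

In both cases, the empirical law of $(s,w_r)$ and the moment $\av{w_r^21\{w_r\le R\}}$ converge uniformly on these stretches to those of the limiting solution.
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. In the second case, shift the clock so that $t_n$ is at zero. Also subtract from $K$, $G$ and $v$ the values of $K$, $G$ and $G$, respectively, at the preceding regular round; this leaves $w=e^{G-v}$ unchanged.

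By \eqref{eq:sizes} and (B), the measures with masses $k_r$ and $k_re^{G_r(s)}$ at $\chi_r$ converge along a subsequence, to measures $dK$ and $d\Xi_s$ with locally bounded densities. By \eqref{eq:irr}, the irregular part of $N$ vanishes in the limit. The regular part converges under $\bE$ to Brownian motion, by the invariance principle. The remote terms of \eqref{eq:Omega} are uniformly small by \eqref{eq:growth} and \eqref{eq:osc}. So Lemmas \ref{lem:rep} and \ref{lem:lln}(c) show that the empirical law of $(s,e^{-v_t})$ converges, locally uniformly in the clock, to that of $(s,U_\chi)$, where
\[
1/U_\chi=e^{B_\chi}+\int_0^\chi e^{B_\chi-B_r}d\Xi_s(r)\qquad\text{or}\qquad1/U_\chi=\int_{-\infty}^\chi e^{B_\chi-B_r}d\Xi_s(r)
\]
in the two cases. The vector $P_s(\chi)=\E[U_\chi1_s]$ is positive and continuous in $\chi$.

Consider a regular round $t$, possibly $t_n$. Since $\av{w_t}=1$, $G_t$ is bounded above. Since $\E[\mu G_t]$ equals $\nu\ell_t$ up to the shift, and $\ell$ increases, $G_t$ is also bounded below. By \eqref{eq:ui}, the weights are uniformly integrable, so $\av{e^{-v_t}1_s}=P_s(\chi_t)+o(1)$. By \eqref{eq:prof}, $e^{G_t}=\sT(P(\chi_t))/P(\chi_t)+o(1)$.

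Thus $G$ converges locally uniformly to a continuous function, and $d\Xi=e^GdK$. The process $w=e^GU$ has the form \eqref{eq:explicit} and satisfies \eqref{eq:clock}. The convergence of $\av{w_r^21\{w_r\le R\}}$ to $m_\chi$ follows from Lemma \ref{lem:rep}.

In a regular round, Lemma \ref{lem:tilt} gives
\begin{equation}\label{eq:split}
\alpha_r/\beta\ge\gamma_r\ge(1-\nn)\Big(\lambda_r\av{w_r^21\{w_r\le R\}}+\av{w_rb_r1\{w_r>R\}}\Big).
\end{equation}
Multiplying by $\alpha_r$ and summing gives $m\,dK\le d\chi/\beta$. On the other hand, \eqref{eq:drop} gives $d\ell\ge c_\beta\,d\chi$. By \eqref{eq:ell}, both are equalities. So the limit satisfies \eqref{eq:work}, and Lemma \ref{lem:sde} identifies it.
\end{proof}

If (B) were the first to fail for infinitely many $n$, Lemma \ref{lem:limit} at the failing round would contradict the choice of $C_0$. By Lemma \ref{lem:rare}, neither condition fails up to clock $e^{2R}$. Thus Lemma \ref{lem:limit} applies to every sequence of regular rounds.

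\begin{proof}[Proof of Theorem \ref{thm:path}]
We first convert the clock into rounds, on a stretch of bounded length.

Since $m\,dK=d\chi/\beta$, the inequalities \eqref{eq:split} are tight on average. So all but $o(a^{-2})$ regular rounds satisfy $\gamma_r=\lambda_rm+o(a)$ and $\av{w_rb_r1\{w_r>R\}}=o(a)$. For such a round, $I(b)\le\lambda wb$ gives
\[
(1-o(1))\,a^2/2=\av{I(b_r)}=\lambda_r^2m/2+o(a^2).
\]
Hence $\lambda_r\sim a/\sqrt m$, $\alpha_r\sim\beta a\sqrt m$ and $k_r\sim\beta a^2$.

The irregular rounds have $\sum\alpha_r^2=o(1)$ by \eqref{eq:irr}. So do the relevant rounds after the initial phase, by \eqref{eq:drop} and $d\ell=c_\beta\,d\chi$. By \eqref{eq:sizes}, both kinds number $o(a^{-2})$ and have $\sum\alpha_r=o(1/a)$. The initial phase obeys the same two bounds.

So on each bounded stretch, $a^2$ times the number of rounds is the increment of $K/\beta$, up to $o(1)$. Likewise, $a\sum\alpha_r$ is the increment of $\beta\int\sqrt{m_\tau}\,d\tau$, up to $o(1)$. In particular, clock $e^{2R}$ is reached only after $\tau=e^R$, and (iv) holds.

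Let $t$ lie between two consecutive regular rounds $r$ and $r'$. Then $\ell_t=\ell_r+o(1)$ by monotonicity, and $e^{-v_t}$ has the same limiting law as $e^{-v_r}$. By Fatou's lemma, $\phi_t$ asymptotically minimizes the limiting loss, which is coercive and strictly convex. So $\phi_t=\phi_r+o(1)$.

This proves (i) and (ii) along sequences with bounded $\tau$. Along sequences with $\tau\to\infty$, both the run and the limit are asymptotically stationary, by Lemmas \ref{lem:limit} and \ref{lem:sde}. This gives (i), and (ii) follows by adding the increments over unit stretches. Since the sequences are arbitrary, the convergence is uniform.

For (iii), let $\theta$ be the vector of all irrelevant coefficients in $F_t$. On a test point, $yF_t=\phi_t(s)+\sum_j\theta_jy\xi_j$, and the $y\xi_j$ are independent uniform signs, independent of $s$. For bounded $\tau$, $\theta$ is the sum of a vector with entries $O(a)$ and squared norm $\sigma_\tau^2+o(1)$, and a vector of norm $o(1)$. The central limit theorem gives the claim.

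Now let $\tau\to\infty$. For any fixed $l$, a stretch of length $l$ adds to $\theta$ a vector of norm at most $\sqrt l+o(1)$. So $\limsup|\theta|/\tau\le C/\sqrt l$, and thus $|\theta|=o(\tau)$. Also $\phi_t/\tau\to(\beta/\nu)yf_\star$ by (ii). By Chebyshev's inequality, $\Err(F_t)\to\PP(yf_\star<0)$. This is also the limit of $\Err_\star(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:margin}]
By the minimax theorem, the maximum margin over convex combinations is $\min_w\gamma(w)$, and $\kappa_n$ is the same with absolute values of edges.

Since $1-\mu\in\cV$, every $w$ satisfies $\av{w\mu}\ge1-C\gamma(w)$. So \eqref{eq:edge} with $q=\mu$ gives $\gamma(w)\ge(1-o(1))a/\sqrt\nu$ for all $w$. Conversely, take $w$ proportional to the empirical version of $\mu$. Then $w$ is positive and depends only on the types, all relevant edges vanish, and $\|w\|^2\to1/\nu$. By Hoeffding's inequality and a union bound, all irrelevant edges are at most $(1+o(1))a/\sqrt\nu$ in absolute value. This proves the first claim.

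By the definition of $\ell_t$,
\begin{equation}\label{eq:minmargin}
\ell_t-\log n\le\min_i(yF_t)_i\le\ell_t .
\end{equation}
For $\tau\gg\log n$, Theorem \ref{thm:path}(ii) and Proposition \ref{prop:limit} give $\ell_t\sim\beta\tau/\nu$ and $\sum_{r<t}\alpha_r\sim\beta\sqrt{m_\star}\,\tau/a$. Hence
\[
\mg(F_t)\sim\frac a{\nu\sqrt{m_\star}}=\sqrt{1-\beta/2}\;\frac a{\sqrt\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:error} and Corollary \ref{cor:bayes}]
The training error vanishes by \eqref{eq:minmargin} and $\ell_t\sim\beta\tau/\nu$. The limit of the test error was found in the proof of Theorem \ref{thm:path}(iii).

In the setting of the corollary, $f_\star(x)=\E[y\mid x]$, and $\bar\phi_0$ is $y$ times half the log-odds. Both give the Bayes rule. As $\tau\downarrow0$ we have $\sigma_\tau\to0$, so $\Err_\star(\tau)$ tends to the Bayes error. For $0<\tau<\infty$, the Gaussian noise makes the limiting classifier disagree with the Bayes rule with positive probability at every $x$, so its error is strictly larger.
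\end{proof}

\end{document}
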